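\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

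\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Full Eigenstate Thermalization for Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u_1,\dots,u_N$ be the eigenvectors of a real symmetric or complex Hermitian Wigner matrix, and consider their overlaps $u_i^*Au_j$ with bounded deterministic matrices. We show that the joint cumulant of any $m$ overlaps equals $N^{1-m}$ times an explicit sum of free cumulants of the matrices, up to an error $\cO(N^{-m+\eps})$. The indices are not averaged and may lie anywhere in the spectrum. For Wigner matrices with smooth entries, this proves the full eigenstate thermalization hypothesis of Foini and Kurchan at every order, with an optimal error and even conditionally on the spectrum. For arbitrary entries, including discrete ones, we prove the same asymptotics after suppressing the unlikely event of nearly degenerate eigenvalues by an explicit weight.
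\end{abstract}

\section{Introduction}

The eigenstate thermalization hypothesis (ETH) of Deutsch~\cite{Deutsch} and Srednicki~\cite{Srednicki} explains the relaxation of a closed quantum system through the \emph{overlaps} $u_i^*Au_j$ of an observable $A$ with the eigenvectors of the Hamiltonian. If the Hamiltonian is an $N\times N$ Wigner matrix $W$, it asserts that $u_i^*Au_j$ differs from $\langle A\rangle\delta_{ij}$ by about $N^{-1/2}$, where $\langle A\rangle:=N^{-1}\Tr A$. This was proved in~\cite{CES-ETH}, see also~\cite{CEH}. The fluctuations are asymptotically Gaussian, both for eigenvector entries~\cite{KY,BY,MY,BL} and for overlaps~\cite{CES-normal,BC}.

\medskip
The Gaussian picture is too coarse to describe correlations at several times. These are given by the traces
\begin{equation}\label{eq-chain}
\langle f_1(W)A_1\cdots f_k(W)A_k\rangle=\frac1N\sum_{i_1,\dots,i_k}\ \prod_{a=1}^kf_a(\lambda_{i_a})\,u_{i_a}^*A_au_{i_{a+1}},\qquad i_{k+1}:=i_1,
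\end{equation}
with $f_a(x)=e^{\ri t_ax}$. For distinct indices, the product of overlaps has typical size $N^{-k/2}$. However, a bias as small as $N^{1-k}$ already contributes to~\eqref{eq-chain} at leading order. Foini and Kurchan~\cite{FK} therefore proposed what is now called the \emph{full ETH}: a cyclic product of $k$ overlaps with distinct indices has an expectation of order $N^{1-k}$ with a smooth coefficient, and expectations with repeated indices factorize into cycles. Pappalardi, Foini and Kurchan~\cite{PFK} identified the coefficients with free cumulants $\kappa_k$. For a Wigner matrix, the prediction reads
\begin{equation}\label{eq-FK}
\E\prod_{a=1}^ku_{i_a}^*A_au_{i_{a+1}}\approx N^{1-k}\kappa_k(A_1,\dots,A_k),\qquad i_1,\dots,i_k\text{ distinct}.
\end{equation}
The full ETH is supported by numerics for lattice models~\cite{PFP}. It holds for invariant ensembles, whose eigenvectors are exactly Haar distributed~\cite{CMSS,SW}.

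\medskip
For Wigner matrices, two kinds of results come close to~\eqref{eq-FK}. The first concerns the sum~\eqref{eq-chain}. Its deterministic approximation was found by Cipolloni, Erd\H{o}s and Schr\"oder~\cite{CES-therm,CES-LL}, and its fluctuations were determined by Reker~\cite{Reker}. These works exhibit the structure of free probability, but the test functions average over many eigenvalues. The second kind consists of the Gaussian limit theorems above, which do treat individual eigenvectors. They show that the left-hand side of~\eqref{eq-FK} is small compared to $N^{-k/2}$. Even a convergence rate $N^{-1/2}$, as obtained for eigenvector entries in~\cite{BL}, would not detect the right-hand side for any $k\geq3$. To our knowledge, \eqref{eq-FK} has remained open for every $k\geq 3$.

\medskip
We prove~\eqref{eq-FK} for every $k$, with relative error $N^{-1+\eps}$, together with the factorization property (Corollary~\ref{cor-ETH}). Both follow from a formula for all joint cumulants of overlaps with arbitrary indices. For smooth entries the formula holds as it stands (Theorem~\ref{thm-smooth}). For general entries, such as Bernoulli variables, we insert a weight that is close to one with probability tending to one (Theorem~\ref{thm-general}). We do not know how to remove this weight for discrete entries.

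\medskip
For a Haar matrix, rotation invariance yields a recursion for the moments~\cite{CM}. We show that a Wigner matrix satisfies the cumulant version of this recursion approximately. The difficulty is that the cumulants are smaller than the typical size of the random variables by an arbitrarily large power of $N$. Thus no error term may be estimated by moving an absolute value inside the expectation. Instead, we regard each cumulant as a function of a small deterministic finite-rank shift $Y$ of $W$. The error terms are derivatives of this function. A wave operator shows that the function is extremely close to a polynomial, so its derivatives are bounded by its \emph{values}. This turns the approximate recursion into a self-improving inequality. The only deep inputs are the single-resolvent local law and eigenvalue rigidity.

Several ingredients have a history. The cumulant expansion entered random matrix theory in~\cite{KKP}. It was used for loop equations of eigenvalues at the microscopic scale in~\cite{BH}, and for hierarchies of cumulants of resolvent traces in~\cite{EK}. Wave operators come from scattering theory. Bounding derivatives of a polynomial by its values is classical and is also the basis of~\cite{CGTV}. Our weight is built from the regularized gap of~\cite{TV}. The two arguments in the appendix are adapted from~\cite{EPRSY} and~\cite{NTV}.

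\medskip
Section~\ref{sect-results} states the main results. Section~\ref{sect-shifts} formulates a stronger statement for shifted matrices, which is suitable for induction. The proofs are in Section~\ref{sect-proofs}, except for two standard estimates that are postponed to the appendix.

\subsection{Notation and Conventions}
We write $[k]=\{1,\dots,k\}$, and $f\lesssim g$ or $f=\cO(g)$ if $|f|\leq Cg$ for an $N$-independent constant $C$. An event holds \emph{with very high probability} if its complement has probability $\cO(N^{-D})$ for every $D$. We write $f\prec g$ if, for every $\eps>0$, the bound $|f|\leq N^\eps g$ holds with very high probability. The symbols $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_1$ denote the operator (or Euclidean) norm, the unnormalized Hilbert--Schmidt norm and the $\ell^1$ norm of a vector. The standard basis is $(e_x)$, and $E_{xy}:=e_xe_y^*$.

\begin{assumption}[Wigner matrix]\label{as-Wigner}
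The entries of $W=W^*$ are centered and independent up to symmetry. They satisfy $\E|W_{xy}|^2=1/N$ for $x\neq y$ and $\E W_{xx}^2=\sigma^2/N$ for some $\sigma>0$, as well as $\E|\sqrt NW_{xy}|^p\leq C_p$ for all $p\in\N$. Either $W$ is real, in which case we set $\tau:=1$, or $\E W_{xy}^2=0$ for $x\neq y$, in which case we set $\tau:=0$.
\end{assumption}

The entries need not be identically distributed. For part of our results we add the following condition.

\begin{assumption}[Smooth entries]\label{as-smooth}
Each $\sqrt NW_{xy}$, viewed as a random element of $\R$ or $\R^2$, has a density $e^{-V_{xy}}$ with $|\partial^\alpha V_{xy}(w)|\leq C_\alpha(1+|w|)^{C_\alpha}$ for all multi-indices $\alpha\neq0$.
\end{assumption}

We denote by $\lambda_1\leq\dots\leq\lambda_N$ the eigenvalues and by $u_1,\dots,u_N$ the orthonormal eigenvectors of the matrix under consideration. The eigenvectors are multiplied by independent uniform phases (signs in the real case). We use the triple $X=(i,A,j)$ and the overlap $u_i^*Au_j$ interchangeably. In the real case, the \emph{flipped} triple $(j,A^t,i)$ describes the same random variable.

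Classical joint cumulants are denoted by $\cC(X_1,\dots,X_m)$. For a function $\omega$ of the spectrum, we set $\E^\omega[\,\cdot\,]:=\E[\omega\,\cdot\,]/\E\omega$ and write $\cC^\omega$ for the corresponding cumulants. The free cumulants $\kappa_k$ are defined by
\begin{displaymath}
\langle A_1\cdots A_k\rangle=\sum_{\pi\in NC(k)}\ \prod_{S\in\pi}\kappa_{|S|}(A_a:a\in S),
\end{displaymath}
where $NC(k)$ is the set of non-crossing partitions of $[k]$, see~\cite{NS}.

\subsection{Preliminaries: Local Law and Cumulant Expansion}
Let $G(z):=(W-z)^{-1}$ and let $\gamma_i$ be the $i/N$-quantile of the semicircle law.

\begin{theorem}[{\cite[Thm.~2.12]{BEKYY}, \cite[Thm.~7.6]{EKYY}}]\label{thm-LL}
Under Assumption~\ref{as-Wigner}, uniformly in deterministic unit vectors $v,w$ and $\eta\in[1/(2N),2/N]$,
\begin{equation}\label{eq-LL}
\sup_{E\in\R}|v^*G(E+\ri\eta)w|\prec1,\qquad\max_i|\lambda_i-\gamma_i|\prec N^{-2/3}.
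\end{equation}
\end{theorem}

The cited results apply after multiplying $W$ by a factor $1+\cO(1/N)$. They give the first bound for $\eta=N^{-1+\eps}$. It extends to smaller $\eta$ because $\eta\mapsto\eta\Im G(E+\ri\eta)$ is increasing. In particular, $|u_i(x)|\prec N^{-1/2}$.

\medskip
We also use the cumulant expansion, see~\cite[Lem.~2.4]{HKR} and~\cite[Lem.~7.1]{HK}. If $h$ is a centered real or complex random variable and $f$ is smooth, then $\E hf(h)$ is the sum over $r\in[L]$ of the cumulants of $(h,\bar h)$ of order $r+1$ times the expected derivatives of $f$ of order $r$, with the usual factorials. For any $t>0$, the remainder is at most a constant times
\begin{equation}\label{eq-remainder}
\E|h|^{L+2}\sup_{|w|\leq t}|D^{L+1}f(w)|+\E\big[|h|^{L+2}\mathbf 1_{|h|>t}\big]\,\|D^{L+1}f\|_\infty .
\end{equation}

\section{Main Results}\label{sect-results}

\subsection{Joint Cumulants of Eigenvector Overlaps}
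The leading term is a sum over all ways of arranging the overlaps into a single closed chain.

\begin{definition}\label{def-k}
For triples $X_a=(i_a,A_a,j_a)$, $a\in[m]$, set
\begin{equation}\label{eq-defk}
\fk[X_1,\dots,X_m]:=\sum\delta_{j_1i_2'}\delta_{j_2'i_3'}\cdots\delta_{j_m'i_1}\,\kappa_m(A_1,A_2',\dots,A_m').
\end{equation}
The sum runs over the $(m-1)!$ orderings $(i_a',A_a',j_a')_{a=2}^m$ of $X_2,\dots,X_m$. In the real case it also runs over the $2^{m-1}$ ways of flipping some of these triples. For $m=1$ we have $\fk[X_1]=\delta_{i_1j_1}\langle A_1\rangle$.
\end{definition}

\begin{theorem}[Smooth entries]\label{thm-smooth}
Let $W$ satisfy Assumptions~\ref{as-Wigner} and~\ref{as-smooth}, and fix $m\in\N$ and $\eps>0$. Uniformly in all indices $i_a,j_a\in[N]$ and all deterministic $A_a\in\C^{N\times N}$ with $\|A_a\|\leq1$,
\begin{equation}\label{eq-main}
\cC\big(u_{i_1}^*A_1u_{j_1},\dots,u_{i_m}^*A_mu_{j_m}\big)=N^{1-m}\,\fk[X_1,\dots,X_m]+\cO(N^{-m+\eps}).
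\end{equation}
The same holds for $\cC^\omega$, uniformly over all measurable functions $\omega$ of the spectrum with $0\leq\omega\leq1$ and $\E\omega\geq1/2$.
\end{theorem}

Without a density, eigenvalues may coincide, and the individual eigenvectors are then undefined. For $I\subset[N]$ and $\theta>0$, we introduce the weight
\begin{equation}\label{eq-weight}
\omega_{I,\theta}:=\exp\Big(-N^{-2-2\theta}\sum_{i\in I}Q_i\Big),\qquad Q_i:=\sum_{j\neq i}\frac1{(\lambda_i-\lambda_j)^2}.
\end{equation}
It suppresses gaps next to $\lambda_i$, $i\in I$, that are much smaller than $N^{-1-\theta}$.

\begin{theorem}[Arbitrary entries]\label{thm-general}
Let $W$ satisfy Assumption~\ref{as-Wigner}, fix $m\in\N$ and $\eps>0$, and let $\theta>0$ be fixed and small enough in terms of $m$ and $\eps$. Let $|I|\leq2m$ and $\omega=\omega_{I,\theta}$. Then $\E\omega=1-\cO(N^{-\theta/3})$, and~\eqref{eq-main} holds for $\cC^\omega$ at all orders up to $m$, uniformly in $I$, in $i_a,j_a\in I$ and in $\|A_a\|\leq1$.
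\end{theorem}

\begin{example}
For a Hermitian (in the real case, real symmetric) matrix $A$, the $m$-th cumulant of $u_i^*Au_i$ is
\begin{displaymath}
(1+\tau)^{m-1}(m-1)!\,\kappa_m(A,\dots,A)\,N^{1-m}+\cO(N^{-m+\eps}).
\end{displaymath}
Thus the leading order of every non-Gaussian correction to the central limit theorem of~\cite{CES-normal} is independent of the entry distribution.
\end{example}

\begin{remark}[Optimality]
For the GUE and a traceless Hermitian $A$, the covariance of $u_1^*Au_1$ and $u_2^*Au_2$ is $-\langle A^2\rangle/(N^2-1)$, whereas $\fk=0$. Hence the error in~\eqref{eq-main} cannot be improved beyond the factor $N^\eps$. Terms of order $N^{-m}$ contribute to the covariance of the traces~\eqref{eq-chain}, which depends on the fourth cumulant of the entries~\cite{Reker}. We do not identify these terms.
\end{remark}

\subsection{Application to the Full Eigenstate Thermalization Hypothesis}
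Call $S\subset[m]$ \emph{balanced} if each index occurs equally often among $(i_a)_{a\in S}$ and among $(j_a)_{a\in S}$. In the real case, we instead require that each index occurs an even number of times in total. We write $X_S:=(X_a)_{a\in S}$.

\begin{corollary}[Full ETH]\label{cor-ETH}
Work in the setting of Theorem~\ref{thm-smooth} with $\omega=1$, or in that of Theorem~\ref{thm-general}.
\begin{itemize}
\item[(i)] If $i_1,\dots,i_m$ are distinct and $i_{m+1}:=i_1$, then
\begin{displaymath}
\E^\omega\prod_{a=1}^mu_{i_a}^*A_au_{i_{a+1}}=N^{1-m}\big(\kappa_m(A_1,\dots,A_m)+\cO(N^{-1+\eps})\big).
\end{displaymath}
\item[(ii)] For arbitrary indices, $\E^\omega\prod_aX_a=0$ unless $[m]$ is balanced. If $[m]$ is balanced, let $c$ be the largest number of blocks in a partition of $[m]$ into balanced sets. Then
\begin{equation}\label{eq-moments}
\E^\omega\prod_{a=1}^mX_a=N^{c-m}\Big(\sum_{\pi}\prod_{S\in\pi}\fk[X_S]+\cO(N^{-1+\eps})\Big),
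\end{equation}
where $\pi$ runs over the partitions of $[m]$ into $c$ balanced sets.
\item[(iii)] For smooth entries, (i) and (ii) also hold for the conditional expectation given $\lambda_1,\dots,\lambda_N$, with the error measured in $L^1(\P)$.
\end{itemize}
\end{corollary}

Part (ii) contains the factorization postulated in~\cite{FK}. For instance, consider two cycles as in (i), of lengths $k$ and $l$, that share exactly one index. The expectation of their product is $N^{2-k-l}(\kappa_k\kappa_l+\cO(N^{-1+\eps}))$, with each free cumulant evaluated on the matrices of its cycle.

\section{Cumulants under Finite-Rank Shifts}\label{sect-shifts}

\subsection{Weights, Shifts and Regularity}
Fix $\theta\in(0,1/20]$ and a set $I\subset[N]$ of bounded cardinality, which contains the indices of all overlaps below. We treat two settings at once. In both, $W$ satisfies Assumption~\ref{as-Wigner} and $\E\omega_0(W)\geq1/3$.
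\begin{itemize}
\item[(G)] $W=W'+\sqrt T\,W_G$ with $T=N^{-\theta}$. Here $W_G$ is a GUE or GOE matrix independent of $W'$, and $(1-T)^{-1/2}W'$ satisfies Assumption~\ref{as-Wigner} with $\sigma$ replaced by $\sigma+o(1)$. The weight $\omega_0$ is any measurable function of the spectrum with values in $[0,1]$.
\item[(D)] $T=0$, $W'=W$ and $\omega_0=\omega_{I,\theta}$.
\end{itemize}
Fix a smooth compactly supported function $\chi$ with $\chi(x)=x$ near zero, and set $h_k:=\chi(\sqrt N(\lambda_k-\gamma_k))$. Let $\cW_n$ be the set of weights
\begin{displaymath}
\omega=\omega_0\prod_{l=1}^n(1+s_lh_{k_l}),\qquad s_l\in\C,\quad|s_l|\leq1,\quad k_l\in I.
\end{displaymath}
Let $\cY_n$ be the set of deterministic Hermitian matrices $Y$ with
\begin{displaymath}
\operatorname{rank}Y\leq n,\qquad\|Y\|\leq n\rho,\qquad\text{where }\rho:=N^{-4\theta}.
\end{displaymath}
Implicit constants may depend on $n$, $\theta$ and $|I|$.

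A matrix $Y$ is \emph{supported} on a subspace $\cV$ if $Y=\Pi Y\Pi$, where $\Pi$ is the orthogonal projection onto $\cV$. A \emph{direction} is a Hermitian matrix of bounded rank and norm at most one. In the real case, Hermitian matrices are understood to be real, and subspaces to be spanned by real vectors. We extend derivatives complex linearly in the directions and write $\partial_{xy}$ for the derivative along $E_{xy}+\tau E_{yx}$.

A \emph{monomial} of degree $m\geq0$ is a function
\begin{displaymath}
\Psi(H)=\omega(H)\,\E_{\mathrm{phases}}\prod_{a=1}^mu_{i_a}^*A_au_{j_a},\qquad\omega\in\cW_n,\quad\|A_a\|\leq1,
\end{displaymath}
of a Hermitian matrix $H$. We set it to zero if some $\lambda_i$, $i\in I$, is degenerate, and we write $\Psi^T(H):=\E\Psi(H+\sqrt T\,W_G)$. Finally, $\cC_Y^\omega$ denotes the cumulants of the overlaps of $W+Y$ with respect to the weight $\omega(W+Y)$.

\begin{lemma}[Regularity]\label{lem-reg}
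Let $\omega\in\cW_n$, $\dim\cV\leq n$ and $r\in\N$.
\begin{itemize}
\item[(i)] If $\Psi$ is a monomial of degree $m$, then $\Psi^T$ is smooth, and its $r$-th derivatives in any directions are $\cO(N^{m/2+2r})$ everywhere. With very high probability, its $r$-th derivatives at $W'+Y$ in directions supported on $\cV$ are $\cO(N^{m/2+3\theta r})$, simultaneously for all $Y\in\cY_n$ supported on $\cV$.
\item[(ii)] For $Y\in\cY_n$ we have $|\lambda_k(W+Y)-\gamma_k|\prec N^{-2/3}$ and $\E\omega(W+Y)=\E\omega_0(W)+o(1)$.
\item[(iii)] Let $f(Y)$ be $N^m\cC^\omega_Y(X_1,\dots,X_m)$ or $\log\E\omega(W+Y)$, minus any smooth function whose derivatives of positive order are $\cO(1)$. For $Y\in\cY_n$ and any $D$, the $r$-th derivatives of $f$ at $Y$ in directions supported on $\cV$ are
\begin{equation}\label{eq-values}
\cO\Big(\rho^{-r}\sup_{Y_1}|f(Y+Y_1)|+N^{-D}\Big),
\end{equation}
where $Y_1$ runs over the Hermitian matrices supported on $\cV$ with $\|Y_1\|\leq\rho$.
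\end{itemize}
\end{lemma}

\subsection{Statement of the Result for Shifted Matrices}
We normalize the cumulants as
\begin{displaymath}
K[X_1,\dots,X_m]:=N^{m-1}\cC^\omega_Y(X_1,\dots,X_m)
\end{displaymath}
and call $K$ a \emph{closed} cumulant if all matrices are bounded. Taking the first matrix to be $Npq^*$ with $p,q\in\C^N$ gives the \emph{open} cumulant
\begin{displaymath}
\cA(q)=\cA(q;Y):=K[(i,Npq^*,j),X_2,\dots,X_m].
\end{displaymath}
It is linear in $p$ and antilinear in $q$.

For $X_1=(i,B,j)$, the recursion behind our results involves the expression
\begin{align}
\cH[X_1,\dots,X_m]:=\mathbf 1_{m=1}\delta_{ij}\langle B\rangle+\sum_{(k,A,l)}\Big(&\delta_{jk}K[(i,BA,l),X_{J}]\nonumber\\
&-\sum_{S\sqcup S'=J}K[(i,B,l),X_S]\,K[(k,A,j),X_{S'}]\Big).\label{eq-defH}
\end{align}
Here $(k,A,l)$ runs over the triples $X_a$, $2\leq a\leq m$, and in the real case also over their flips. Moreover, $J:=\{2,\dots,m\}\setminus\{a\}$, and $S,S'$ may be empty. All cumulants in~\eqref{eq-defH} have order less than $m$. For $B=Npq^*$ we abbreviate~\eqref{eq-defH} by $\cH(q)$. In this case the cumulants containing $B$ are open and the others are closed.

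\begin{lemma}\label{lem-recursion}
If $K$ is replaced by $\fk$ in~\eqref{eq-defH}, the result is $\fk[X_1,\dots,X_m]$.
\end{lemma}

Unlike the closed cumulants, the open ones depend on the shift at leading order. Set $R_k(Y):=(1-\gamma_kY+Y^2)^{-1}$.

\begin{definition}\label{def-M}
The approximation $M(q)=M(q;Y)$ of $\cA(q)$ is defined by recursion on $m$. It is obtained from $\cH(R_j(Y)q)$ by replacing each open cumulant by its approximation and each closed cumulant by $\fk$.
\end{definition}

For $m=1$ we have $M(q)=\delta_{ij}\,q^*R_j(Y)p$. By induction,
\begin{equation}\label{eq-Mform}
M(q;Y)=\sum_\nu c_\nu\,q^*\Omega_\nu(Y)p.
\end{equation}
The sum has boundedly many terms, the coefficients $c_\nu$ are bounded and independent of $Y,p,q$, and each $\Omega_\nu$ is a product of matrices $R_k(Y)$, $A_a$ and $A_a^t$. In particular, $M$ does not depend on $\omega$.

\begin{theorem}\label{thm-shift}
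For every $m\in\N$ there are $C_m,\theta_m>0$, depending only on $m$, such that the following holds in both settings for $\theta\leq\theta_m$ and every $n$. Uniformly in $Y\in\cY_n$, $\omega\in\cW_n$, the indices in $I$, and $\|A_a\|,\|p\|,\|q\|\leq1$,
\begin{align}
|\cA(q)-M(q)|&\lesssim N^{-1/2+C_m\theta},\label{eq-open}\\
|K[X_1,\dots,X_m]-\fk[X_1,\dots,X_m]|&\lesssim N^{-1+C_m\theta}.\label{eq-closed}
\end{align}
\end{theorem}

\section{Proofs}\label{sect-proofs}

\subsection{Proof of Lemma~\ref{lem-reg} (Regularity)}
We use the norm $\nn{Z}:=N\|Z\|+\sqrt N\|Z\|_{\HS}$. Call a Hermitian matrix $H$ \emph{$\cV$-good} if its resolvent satisfies $\sup_E\|\Pi G(E+\ri/N)\Pi\|\leq N^\theta$. For such $H$, a small finite-rank perturbation amounts to a rotation together with a perturbation on the scale $1/N$.

\begin{lemma}[Wave operator]\label{lem-wave}
Let $H$ be $\cV$-good with $\dim\cV\leq n$. On the set of complex matrices $Y$ supported on $\cV$ with $\|Y\|\leq N^{-2\theta}$, there are holomorphic matrix functions $U(Y)$ and $Z(Y)$ such that
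\begin{displaymath}
H+Y=U(H+Z)U^{-1},\qquad\|U^{\pm1}\|\lesssim1,\qquad\nn{Z}\lesssim1 .
\end{displaymath}
If $Y$ is Hermitian, then $U$ is unitary and $Z$ is Hermitian. If moreover $H$ and $Y$ are real, so are $U$ and $Z$.
\end{lemma}

\begin{proof}
Let $\eta:=1/N$. For $|\Im z|=\eta$, the matrix $\Gamma(z):=(1+Y\Pi G(z)\Pi)^{-1}Y$ is supported on $\cV$ and has norm at most $2N^{-2\theta}$. It satisfies $(H+Y-z)G(z)\Gamma(z)=Y$. Define $\Omega_\pm$ on the eigenbasis of $H$ by
\begin{displaymath}
\Omega_\pm u_j:=u_j-G(z_j)\Gamma(z_j)u_j,\qquad z_j:=\lambda_j\pm\ri\eta.
\end{displaymath}
Then $(H+Y-z_j)\Omega_\pm u_j=\mp\ri\eta u_j$, which means that
\begin{equation}\label{eq-intertwine}
(H+Y)\Omega_\pm-\Omega_\pm H=\pm\ri\eta(\Omega_\pm-1).
\end{equation}
With $w_j:=\|\Pi u_j\|$, we have
\begin{displaymath}
|u_k^*(\Omega_\pm-1)u_j|\leq\frac{2N^{-2\theta}w_kw_j}{|\lambda_k-\lambda_j+\ri\eta|}.
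\end{displaymath}
The measure $\sum_jw_j^2\delta_{\lambda_j}$ has total mass at most $n$. As $H$ is $\cV$-good, it gives mass $\cO(N^\theta\eta)$ to every interval of length $\eta$. Schur's test with the vector $(w_j)$ thus yields $\|\Omega_\pm-1\|\lesssim N^{-\theta}\log N$. Summing the squared entries yields $\|\Omega_\pm-1\|_{\HS}\lesssim\sqrt N$.

Set $\Omega:=(\Omega_++\Omega_-)/2$, which is real if $H$ and $Y$ are real. By~\eqref{eq-intertwine}, the matrix $\Xi:=(H+Y)\Omega-\Omega H$ satisfies $\nn{\Xi}\lesssim1$. Write $\Omega^\sharp(Y):=\Omega(Y^*)^*$ and define $\Xi^\sharp$ in the same way. Both are holomorphic in $Y$, and
\begin{displaymath}
[H,\Omega^\sharp\Omega]=\Omega^\sharp\Xi-\Xi^\sharp\Omega .
\end{displaymath}
Since $\|\Omega^\sharp\Omega-1\|=o(1)$, we may define $S:=(\Omega^\sharp\Omega)^{-1/2}$ by a power series. Estimating the commutator term by term gives $\nn{[H,S]}\lesssim1$. Now take $U:=\Omega S$ and $Z:=U^{-1}(\Omega[H,S]+\Xi S)$. For Hermitian $Y$, the matrix $U$ is the unitary factor in the polar decomposition of $\Omega$.
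\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-reg}]
(i) Averaging over the phases shows that a nonzero monomial has the form $\Psi=\Tr[\bB\,\bP(H)]$. Here $\bB$ is deterministic with $\|\bB\|_{\HS}\leq N^{m/2}$, and
\begin{displaymath}
\bP(H)=\omega(H)\,P_{k_1}\otimes\dots\otimes P_{k_m},\qquad P_k:=u_ku_k^*,\quad k_a\in I.
\end{displaymath}
Both $\bP$ and its Gaussian average $\bP^T$ are equivariant under unitary (in the real case, orthogonal) conjugation. We claim that, for all Hermitian $H,Z_1,\dots,Z_r$,
\begin{equation}\label{eq-Psmooth}
\big\|D^r\bP^T(H)[Z_1,\dots,Z_r]\big\|_{\HS}\lesssim\prod_{l=1}^rN^\theta\nn{Z_l}.
\end{equation}
In setting (G), we let the derivatives act on the Gaussian density. As $\|\bP\|_{\HS}\lesssim1$, each derivative costs a factor $\sqrt{N/T}\,\|Z_l\|_{\HS}$, and~\eqref{eq-Psmooth} follows.

In setting (D), put $g:=N^{-1-\theta}$, $\xi^2:=g^2\sum_{i\in I}Q_i(H)$ and $d:=g/(1+\xi)$. For $i\in I$ we have $Q_i\leq d^{-2}$, so $\lambda_i$ has distance at least $d$ from the other eigenvalues. Let $Z$ be complex with $\|Z\|\leq d/4$. On the circle $|z-\lambda_i|=d/2$, the resolvent $G_Z$ of $H+Z$ satisfies $\|G_Z\|_{\HS}\lesssim1/d$. Hence $P_i$, $\lambda_i$ and
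\begin{displaymath}
Q_i(H+Z)=\frac1{2\pi\ri}\oint\frac{\Tr G_Z(z)^2}{z-\lambda_i(H+Z)}\,\mathrm dz
\end{displaymath}
are holomorphic in $Z$, with $\|P_i\|_{\HS}\lesssim1$, $|\lambda_i(H+Z)-\lambda_i(H)|\leq d/4$ and $|Q_i|\lesssim d^{-2}$. By Cauchy's estimates and the chain rule, the left-hand side of~\eqref{eq-Psmooth} is at most a constant times
\begin{displaymath}
e^{-\xi^2}(1+\xi)^{3r}g^{-r}\prod_l\|Z_l\|.
\end{displaymath}
This proves~\eqref{eq-Psmooth}. It also shows that $\bP$ extends smoothly by zero to the matrices with $\xi=\infty$.

The deterministic bound in (i) is immediate from~\eqref{eq-Psmooth}. By~\eqref{eq-LL} and the resolvent identity, with very high probability all the matrices $H=W'+Y$ in (i) are $\cV$-good. For such $H$ and small Hermitian $Y_1$ supported on $\cV$, equivariance gives
\begin{displaymath}
\Psi^T(H+Y_1)=\Tr\big[\bB\,U^{\otimes m}\,\bP^T(H+Z)\,(U^{-1})^{\otimes m}\big],\qquad U=U(Y_1),\quad Z=Z(Y_1).
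\end{displaymath}
By Cauchy's estimates, the $r$-th derivatives of $U^{\pm1}$ (in $\|\cdot\|$) and of $Z$ (in $\nn{\cdot}$) at $Y_1=0$ are $\cO(N^{2\theta r})$. The chain rule and~\eqref{eq-Psmooth} complete the proof of (i).

\medskip
(ii) Apply Lemma~\ref{lem-wave} to $H=W$, with $\cV$ the range of $Y$. With very high probability, the shift moves each eigenvalue by at most $\|Z\|\lesssim1/N$, which gives the first claim. Hence $h_k\prec N^{-1/6}$. Finally, (i) with $m=0$ shows that $\E\omega_0(W+Y)-\E\omega_0(W)=\cO(\rho N^{3\theta})=o(1)$.

\medskip
(iii) Cumulants are polynomials in the moments, and the denominator $\E\omega(W+Y)$ is bounded away from zero by (ii). Thus (i) shows that the $L$-th derivatives of $f$ are $\cO(N^{2m+3\theta L})$ for every $L\geq1$. On the ball $\|Y_1\|\leq\rho$, the function $f(Y+Y_1)$ therefore differs from its Taylor polynomial of degree $L-1$ by $\cO(N^{2m-\theta L})$. Choose $L>r$ so large that this is $\cO(N^{-D}\rho^r)$. After rescaling the ball to radius one, \eqref{eq-values} follows from the equivalence of norms on the polynomials of bounded degree in boundedly many variables.
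\end{proof}

\subsection{Proof of Lemma~\ref{lem-recursion} (Recursion for $\fk$)}
The case $m=1$ is clear, so let $m\geq2$. The formula for free cumulants with a product as an argument~\cite[Thm.~11.12]{NS} gives
\begin{equation}\label{eq-products}
\kappa_m(B,A_2',\dots,A_m')=\kappa_{m-1}(BA_2',A_3',\dots,A_m')-\sum_{r=2}^m\kappa(B,A_{r+1}',\dots,A_m')\,\kappa(A_r',A_2',\dots,A_{r-1}').
\end{equation}
In the last factor we used the cyclic invariance of free cumulants with respect to a trace. Insert~\eqref{eq-products} into~\eqref{eq-defk}. The first term produces the first sum in~\eqref{eq-defH}, with $(k,A,l)$ the triple in position $2$. In the $r$-th summand, let $(k,A,l)$ be the triple in position $r$. Let $S'$ label the triples in positions $2,\dots,r-1$, and let $S$ label those in positions $r+1,\dots,m$. The Kronecker symbols in~\eqref{eq-defk} then split into those of $\fk[(i,B,l),X_S]$ and those of $\fk[(k,A,j),X_{S'}]$. Summing over the orderings and flips within $S$ and $S'$ gives the second sum in~\eqref{eq-defH}.\qed

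\subsection{The Approximate Loop Equation}\label{sect-loop}
We prove Theorem~\ref{thm-shift} by induction on $m$. From now on, we assume that it holds at all orders less than $m$. We write $f\preceq g$ if $|f|\lesssim N^{C\theta}g$ for some $C$ that depends only on $m$. Let $\Theta$ be a power of $N$ such that, at order $m$,
\begin{equation}\label{eq-apriori}
|\cA(q)-M(q)|\lesssim\Theta\quad\text{for every $n$, with the uniformity of Theorem~\ref{thm-shift}.}
\end{equation}
Since overlaps are bounded, $\Theta=N^m$ is admissible.

Fix $Y\in\cY_n$, $\omega\in\cW_n$, $i$, $j$, $\|p\|\leq1$ and $X_2,\dots,X_m$. For $b,c,y\in[N]$, define
\begin{equation}\label{eq-Delta}
\Delta_{bcy}:=N^{-1/2}+\sup_{Y_1}|(\cA-M)(e_c;Y+Y_1)|,\qquad\bar\Delta_b:=\frac1{N^2}\sum_{c,y}\Delta_{bcy}.
\end{equation}
Here $Y_1$ runs over the Hermitian matrices supported on $\operatorname{span}(e_b,e_c,e_y)$ with $\|Y_1\|\leq\rho$.

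\begin{lemma}[Loop equation]\label{lem-loop}
For $\|q\|\lesssim1$, set $\mu_b:=|q_b|+|(Yq)_b|$. Then
\begin{equation}\label{eq-loop}
\cA\big((1-\gamma_jY+Y^2)q\big)-\cH(q)\preceq(1+\Theta)\Big(\frac1N+\frac{\|Yq\|}{\sqrt N}\Big)+\frac1{\sqrt N}\sum_b\mu_b\bar\Delta_b .
\end{equation}
\end{lemma}

\begin{proof}
\underline{Step 1: Generating functions.} Let $t_2,\dots,t_m$ be commuting variables with $t_a^2=0$, and put $t_S:=\prod_{a\in S}t_a$. With all quantities evaluated at $H=W+Y$, define
\begin{displaymath}
F:=\prod_{a=2}^m(1+Nt_aX_a),\qquad\cZ:=\E[\omega F],\qquad\bA(q):=\cZ^{-1}\E\big[\omega N(u_i^*p)(q^*u_j)F\big].
\end{displaymath}
The coefficient of $t_S$ in $\bA(q)$ is the open cumulant with the closed arguments $X_S$. In particular, the \emph{top} coefficient, that of $t_2\cdots t_m$, is $\cA(q)$. Let $\bM(q)$ be the polynomial whose coefficients are the corresponding approximations. The coefficient of $t_S$ in $\ell:=\log\cZ$ is $NK[X_S]$ for $S\neq\emptyset$, and $\log\E\omega$ for $S=\emptyset$. Bounds on these polynomials are meant coefficientwise. For a sequence $\alpha$ of derivatives, set
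\begin{equation}\label{eq-Leibniz}
\cD^\alpha\bA:=\cZ^{-1}\partial^\alpha(\cZ\bA)=\sum(\partial^{\alpha_0}\bA)\prod_{\nu\geq1}\partial^{\alpha_\nu}\ell .
\end{equation}
The sum runs over the ways of splitting $\alpha$ into a possibly empty part $\alpha_0$ and unordered nonempty parts $\alpha_\nu$. Derivatives act on $Y$, with the vector argument of $\bA$ held fixed. Their orders will be bounded in terms of $m$ alone, so the factor $\rho^{-r}$ in~\eqref{eq-values} is absorbed by~$\preceq$.

Since $|S|\leq m-1$, the induction hypothesis shows that $NK[X_S]$ differs from the $Y$-independent number $N\fk[X_S]$ by $\preceq1$. By~\eqref{eq-values}, all derivatives of $\ell$ of positive order, in any directions, are $\preceq1$. Now $\sum_yw_y\partial_{by}$ and $\sum_yw_y\partial_{yb}$ are derivatives along matrices of bounded rank and norm whenever $\|w\|=1$. By duality,
\begin{equation}\label{eq-ell2}
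\sum_y\big(|\partial_{by}\ell|^2+|\partial_{yb}\ell|^2\big)\preceq1\qquad\text{for every }b.
\end{equation}
In the same way, \eqref{eq-Mform}, \eqref{eq-apriori} and the induction hypothesis give
\begin{equation}\label{eq-crude}
\cD^\alpha\bA(q)\preceq(1+\Theta)\|q\|
\end{equation}
for derivatives in any directions. If $\alpha$ involves only the indices $b,c,y$, then~\eqref{eq-values} also gives
\begin{equation}\label{eq-split}
\cD^\alpha\bA(e_c)-\cD^\alpha\bM(e_c)\preceq\Delta_{bcy},\qquad\cD^\alpha\bM(e_c)\preceq1,
\end{equation}
where $\cD^\alpha\bM$ is defined by~\eqref{eq-Leibniz} with $\bM$ in place of $\bA$.

\medskip
\underline{Step 2: Infinitesimal rotations.} Let $J_{cb}:=E_{cb}-\tau E_{bc}$. Let $L_{cb}$ be the derivation that annihilates $\omega$ and maps $u_k^*Au_l$ to $u_k^*[A,J_{cb}]u_l$. Put $x_c:=(u_i^*p)\,u_j(c)$. Orthonormality of the eigenvectors gives
\begin{align*}
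\sum_cL_{cb}x_c&=(N-\tau)x_b-\delta_{ij}p_b+\tau(u_j^*p)\,u_i(b),\\
\sum_cx_c\,L_{cb}(u_k^*Au_l)&=(u_i^*p)\big(u_l(b)\,u_k^*Au_j-\delta_{jk}\,e_b^*Au_l\big)+\tau\,(\text{the same for }(l,A^t,k)).
\end{align*}
We also have $L_{cb}F=\sum_aNt_a(L_{cb}X_a)F$, and cumulants of a product satisfy
\begin{displaymath}
\cC(X'X'',X_J)=\cC(X',X'',X_J)+\sum_{S\sqcup S'=J}\cC(X',X_S)\,\cC(X'',X_{S'}).
\end{displaymath}
Together, these identities show that
\begin{equation}\label{eq-algebra}
\text{the top coefficient of }\ \cZ^{-1}\sum_c\E\big[\omega L_{cb}(x_cF)\big]\ \text{ is }\ \cA(e_b)-\cH(e_b)+\frac1N\cR(e_b).
\end{equation}
Here, with $B=Npq^*$ and the summation convention of~\eqref{eq-defH},
\begin{displaymath}
\cR(q):=\tau K[(j,B,i),X_2,\dots,X_m]-\tau\cA(q)+\sum_{(k,A,l)}K[(i,B,l),(k,A,j),X_J].
\end{displaymath}
This is a bounded sum of open cumulants of order $m$, so $\cR(q)\preceq(1+\Theta)\|q\|$.

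\medskip
\underline{Step 3: Two cumulant expansions.} Let $\Psi$ be a monomial and $H':=W'+Y$. By equivariance, $(L_{cb}\Psi)^T(H')$ is the derivative of $\Psi^T$ at $H'$ along $[J_{cb},H']$. Indeed, the corresponding statement holds for every anti-Hermitian generator (real in the real case), and it extends to $J_{cb}$ by complex linearity. Thus
\begin{displaymath}
\E(L_{cb}\Psi)(W+Y)=\sum_y\E\big[(H'_{by}\partial_{cy}-H'_{yc}\partial_{yb})\Psi^T(H')\big].
\end{displaymath}
We apply the cumulant expansion in $W'_{by}$ and $W'_{yc}$, conditionally on the other entries. Take $t=N^{-1/4}\leq\rho$ in~\eqref{eq-remainder}, and use Lemma~\ref{lem-reg}(i) with a subspace containing $e_b,e_c,e_y$ and the range of $Y$. Since $3\theta\leq3/20$, the remainder is $\cO(N^{-D})$ once $L$ is large in terms of $m$ and $D$. We fix $D$ large in terms of $m$ and omit these remainders from now on.

The variance terms are $(1-T)N^{-1}\partial_{yb}\partial_{cy}$ and $-(1-T)N^{-1}\partial_{cy}\partial_{yb}$. They cancel, up to corrections for $y\in\{b,c\}$ that come from the diagonal variance. All other terms are derivatives of $\E\Psi(W+Y)$ with respect to $Y$. Applying this to the coefficients of $\omega Nx_cF$, we obtain
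\begin{equation}\label{eq-rot}
\cZ^{-1}\sum_c\E\big[\omega L_{cb}(x_cF)\big]=\frac1N\sum_{c,y}\big(Y_{by}\cD_{cy}-Y_{yc}\cD_{yb}\big)\bA(e_c)+\mathsf E_b,
\end{equation}
where
\begin{displaymath}
\mathsf E_b=\frac1N\sum_{c,y}\sum_\alpha c_\alpha N^{-|\alpha|/2}\,\cD^\alpha\bA(e_c).
\end{displaymath}
The coefficients $c_\alpha$ are bounded and may depend on $b,c,y$. The sequences $\alpha$ consist of the derivatives $\partial_{by},\partial_{yb},\partial_{cy},\partial_{yc}$. Either $|\alpha|\geq3$, or $|\alpha|=2$ and $y\in\{b,c\}$.

The first term on the right-hand side of~\eqref{eq-rot} is evaluated with the eigenvalue equation $\sum_cH_{yc}x_c=\lambda_jx_y$. Multiply this equation by $\omega NF$, take the expectation and expand in $W'_{yc}$. Gaussian integration by parts in $W_G$ completes the variance term to $N^{-1}\partial_{cy}$. By Lemma~\ref{lem-reg}(ii), we have $\lambda_j=\gamma_j+N^{-1/2}h_j$ with very high probability. Hence
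\begin{equation}\label{eq-eigen}
\frac1N\sum_c\cD_{cy}\bA(e_c)=\bA\big((\gamma_j-Y)e_y\big)+\frac1{\sqrt N}\cD_s\bA(e_y)+\mathsf E'_y,
\end{equation}
where
\begin{displaymath}
\mathsf E_y'=\sum_c\sum_\alpha c'_\alpha N^{-(|\alpha|+1)/2}\,\cD^\alpha\bA(e_c).
\end{displaymath}
Now $\alpha$ consists of $\partial_{cy}$ and $\partial_{yc}$, and either $|\alpha|\geq2$, or $|\alpha|=1$ and $c=y$. Moreover, $\cD_s\bA:=\partial_s\bA+\bA\,\partial_s\ell$, where $\partial_s$ is the derivative at $s=0$ after replacing $\omega$ by $\omega(1+sh_j)\in\cW_{n+1}$. Our bounds hold uniformly for $|s|\leq1$, and $\fk$ does not depend on $s$. Cauchy's estimate therefore gives $\partial_s\ell\preceq1$, and~\eqref{eq-crude} holds for $\cD_s$ as well.

\medskip
\underline{Step 4: The error terms.} We claim that
\begin{equation}\label{eq-errors}
\mathsf E_b\preceq N^{-1/2}\bar\Delta_b,\qquad\mathsf E_y'\preceq N^{-1/2}\bar\Delta_y+N^{-1}(1+\Theta).
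\end{equation}
Note that $\bar\Delta_b\geq N^{-1/2}$, and that $\Delta_{bcb}=\Delta_{bcc}\leq\Delta_{bcy}$ for every $y$. By~\eqref{eq-split}, the contributions of $\bA-\bM$ obey~\eqref{eq-errors}. So do the contributions of $\bM$, apart from those with $|\alpha|=3$ in $\mathsf E_b$ and $|\alpha|=2$ in $\mathsf E_y'$. For these, it suffices to show that, respectively,
\begin{equation}\label{eq-third}
\frac1{N^2}\sum_{c,y}|\cD^\alpha\bM(e_c)|\preceq N^{-1/2}\qquad\text{and}\qquad\frac1N\sum_c|\cD^\alpha\bM(e_c)|\preceq N^{-1/2}.
\end{equation}

By~\eqref{eq-Mform}, $\partial^{\alpha_0}\bM(e_c)$ is a bounded linear combination of products of factors $v^*\Omega w$. The matrices $\Omega$ are bounded and independent of $b,c,y$. The vectors $v,w$ occurring in a product are $e_c$, $p$, and the two basis vectors of each derivative. Suppose that $e_y$ occurs an odd number of times. Then some factor contains it exactly once, and the average of the modulus of this factor over $y$ is $\cO(N^{-1/2})$ by the Cauchy--Schwarz inequality. The same applies to $e_c$.

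Consider the first bound in~\eqref{eq-third} and expand by~\eqref{eq-Leibniz}. If $|\alpha_0|$ is odd, then $e_y$ occurs an odd number of times. If $\alpha_0$ is empty, then $e_c$ occurs once. If $|\alpha_0|=2$, a single derivative acts on $\ell$, and its average over $y$ is $\preceq N^{-1/2}$ by~\eqref{eq-ell2}.

For the second bound, $e_c$ occurs an odd number of times if $|\alpha_0|$ is even. If $|\alpha_0|=1$, a single derivative acts on $\ell$, and we apply~\eqref{eq-ell2} to the average over $c$. This proves~\eqref{eq-third} and hence~\eqref{eq-errors}.

\medskip
\underline{Step 5: Conclusion.} Multiply~\eqref{eq-rot} by $\bar q_b$ and sum over $b$. Since $\sum_b\bar q_bY_{by}=\overline{(Yq)_y}$, Equation~\eqref{eq-eigen} turns the first term into
\begin{displaymath}
\bA\big((\gamma_jY-Y^2)q\big)+N^{-1/2}\cD_s\bA(Yq)+\sum_y\overline{(Yq)_y}\,\mathsf E_y'.
\end{displaymath}
For the second term, write $Y=\sum_{l\leq n}y_lv_lv_l^*$ with unit vectors $v_l$. The term becomes $-N^{-1}\sum_ly_l\cD_l\bA(v_l)$, where $\cD_l$ differentiates along $v_lq^*+\tau(v_lq^*)^t$. By~\eqref{eq-crude}, this is $\preceq N^{-1}(1+\Theta)$. Finally, take the top coefficient and compare with~\eqref{eq-algebra}. Using~\eqref{eq-errors} and $\|Yq\|_1\leq\sqrt N\|Yq\|$, we arrive at~\eqref{eq-loop}.
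\end{proof}

\subsection{Proof of Theorem~\ref{thm-shift} (Result for Shifted Matrices)}
We keep the assumptions of Section~\ref{sect-loop} and complete the induction step.

\medskip
\underline{Open cumulants.} Let $\|q_0\|\leq1$ and apply Lemma~\ref{lem-loop} to $q:=R_j(Y)q_0$. By Definition~\ref{def-M} and the induction hypothesis, $\cH(q)-M(q_0)\preceq N^{-1/2}$. Thus
\begin{equation}\label{eq-key}
(\cA-M)(q_0;Y)\preceq\frac{1+\Theta}{\sqrt N}+\frac1{\sqrt N}\sum_b\mu_b\bar\Delta_b .
\end{equation}
For a general vector, $\sum_b\mu_b$ may be of order $\sqrt N$, so the trivial bound $\bar\Delta_b\lesssim1+\Theta$ gives no gain. However, $\Delta_{bcy}$ only involves coordinate vectors, and we can estimate it by a first application of~\eqref{eq-key}.

Let $\Pi$ project onto $\operatorname{span}(e_b,e_c,e_y)$, and let $Y_1$ be as in~\eqref{eq-Delta}. Since $Y_1^le_c$ lies in the range of $\Pi$, the identity
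\begin{displaymath}
(Y+Y_1)^ke_c=Y_1^ke_c+\sum_{l=0}^{k-1}(Y+Y_1)^{k-1-l}\,Y\,Y_1^le_c
\end{displaymath}
applies to the power series of $R_j$ and shows the following. Each of the vectors $R_j(Y+Y_1)e_c$ and $(Y+Y_1)R_j(Y+Y_1)e_c$ is the sum of a bounded vector with at most three nonzero coordinates and a vector of norm $\cO(\|Y\Pi\|)$. Their $\ell^1$ norms are therefore $\cO(1+\sqrt N\|Y\Pi\|)$.

Now use~\eqref{eq-key} with the shift $Y+Y_1\in\cY_{n+3}$, the vector $q_0=e_c$ and the trivial bound on $\bar\Delta$. This gives
\begin{displaymath}
\Delta_{bcy}\preceq(1+\Theta)\big(N^{-1/2}+\|Ye_b\|+\|Ye_c\|+\|Ye_y\|\big).
\end{displaymath}
Because $\sum_c\|Ye_c\|^2=\|Y\|_{\HS}^2\lesssim1$, averaging over $c$ and $y$ yields
\begin{displaymath}
\bar\Delta_b\preceq(1+\Theta)\big(N^{-1/2}+\|Ye_b\|\big).
\end{displaymath}
We insert this into~\eqref{eq-key} for a general $q_0$. By the Cauchy--Schwarz inequality, $\sum_b\mu_b(N^{-1/2}+\|Ye_b\|)\lesssim1$. We conclude that
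\begin{displaymath}
|\cA(q_0)-M(q_0)|\lesssim N^{-1/2+C\theta}(1+\Theta)
\end{displaymath}
for every $n$, where $C$ depends only on $m$. In other words, the right-hand side is again admissible in~\eqref{eq-apriori}, after rounding it to a power of $N$ within a factor two. Choose $\theta_m$ such that $C\theta_m\leq1/4$. Starting from $\Theta=N^m$ and iterating $4m+1$ times proves~\eqref{eq-open}.

\medskip
\underline{Closed cumulants.} We may now use $\Theta\preceq N^{-1/2}$ and $\bar\Delta_b\preceq N^{-1/2}$. Apply~\eqref{eq-loop} with $i=i_1$, $j=j_1$, $p=A_1e_b$ and $q=e_b$, and average over $b\in[N]$. The average of $Npq^*$ is $A_1$. Moreover, the averages of $\|Ye_b\|$ and $\|Ye_b\|_1$ are $\cO(N^{-1/2})$ and $\cO(1)$, respectively. By linearity in the first matrix,
\begin{displaymath}
K\big[(i,A_1(1-\gamma_jY+Y^2),j),X_2,\dots,X_m\big]-\cH[X_1,\dots,X_m]\preceq N^{-1}.
\end{displaymath}
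The matrix $A_1(Y^2-\gamma_jY)$ has bounded rank and norm. Its contribution is thus $N^{-1}$ times a bounded sum of open cumulants, which is $\preceq N^{-1}$ by~\eqref{eq-open}. By the induction hypothesis, replacing $K$ by $\fk$ inside $\cH$ also costs $\preceq N^{-1}$. Lemma~\ref{lem-recursion} now gives~\eqref{eq-closed}. For $m=1$, no induction hypothesis was used, so the base case is included.\qed

\subsection{Proof of Theorems~\ref{thm-smooth} and~\ref{thm-general} and Corollary~\ref{cor-ETH} (Full ETH)}
Choose $\theta$ so small that $\theta\leq\theta_{m'}$ and $C_{m'}\theta\leq\eps$ for all $m'\leq m$. The estimate on $\E\omega_{I,\theta}$ is Lemma~\ref{lem-gap} below. It places us in setting (D), and Theorem~\ref{thm-general} is~\eqref{eq-closed} with $Y=0$ and $\omega=\omega_0$.

Under Assumption~\ref{as-smooth}, Lemma~\ref{lem-heat} below provides a matrix as in setting (G) whose law is within $\cO(N^{-m})$ of that of $W$ in total variation. Overlaps and weights are bounded by one, so the cumulants of the two matrices differ by $\cO(N^{-m})$. Hence Theorem~\ref{thm-smooth} also follows from~\eqref{eq-closed}.

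\medskip
We turn to the corollary. The joint law of the eigenvectors is invariant under changing their phases. Therefore, the moment and the cumulant of $X_S$ vanish unless $S$ is balanced. In the moment-cumulant formula, a partition into $c'$ balanced blocks contributes $N^{c'-m}(\prod_S\fk[X_S]+\cO(N^{-1+\eps}))$. This proves (ii). In (i), no proper nonempty subset is balanced, and exactly one term survives in~\eqref{eq-defk}.

For (iii), let $\Phi$ be the product of overlaps minus the main term in~\eqref{eq-moments}, and let $\mathcal E$ be any event determined by the spectrum. The proof of (ii) applies to both $\omega=1$ and $\omega=(1+\mathbf 1_{\mathcal E})/2$. It gives $\E[\mathbf 1_{\mathcal E}\Phi]=\cO(N^{c-m-1+\eps})$, uniformly in $\mathcal E$. Choosing $\mathcal E$ according to the signs of the real and imaginary parts of $\E[\Phi\,|\,\lambda_1,\dots,\lambda_N]$ gives the $L^1$ bound.\qed

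\appendix
\section{Small Gaps and the Reverse Heat Flow}

\begin{lemma}[Small gaps]\label{lem-gap}
Under Assumption~\ref{as-Wigner}, for $\theta\in(0,1/20]$ and $|I|\lesssim1$, we have $\E\omega_{I,\theta}=1-\cO(N^{-\theta/3})$.
\end{lemma}

\begin{proof}
We follow~\cite{NTV}. For $x\in[N]$, let $v^x$ be the $i$-th eigenvector of the minor of $W$ without row and column $x$. Let $w^x$ be the $x$-th column of $W$ without its diagonal entry. The eigenvalue equation for $u_i$ and interlacing give
\begin{displaymath}
|u_i(x)|\,|(v^x)^*w^x|\leq\lambda_{i+1}-\lambda_i.
\end{displaymath}
Fix $\eps>0$ and put $s:=N^{-\theta/2}$. By delocalization, with very high probability at least $N^{1-\eps}$ coordinates satisfy $|u_i(x)|^2\geq1/(2N)$. If $\lambda_{i+1}-\lambda_i\leq s/N$, then $\sqrt N|(v^x)^*w^x|\leq2s$ for all these $x$. The vector $v^x$ is delocalized and independent of $w^x$. By the Berry--Esseen theorem, each of these events therefore has probability $\cO(s)$. Markov's inequality gives $\P(\lambda_{i+1}-\lambda_i\leq s/N)\lesssim N^\eps s$.

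If both gaps next to $\lambda_i$ exceed $s/N$, then~\eqref{eq-LL} implies
\begin{displaymath}
Q_i\leq(1+s^{-2})\,N\Im\Tr G(\lambda_i+\ri/N)\prec N^{2+\theta}.
\end{displaymath}
Hence $\E(1-\omega_{I,\theta})\lesssim N^\eps(N^{-\theta/2}+N^{-\theta})$.
\end{proof}

\begin{lemma}[Reverse heat flow]\label{lem-heat}
Let $W$ satisfy Assumptions~\ref{as-Wigner} and~\ref{as-smooth}, and let $T=N^{-\theta}$. For every $D$, there is a matrix $W'+\sqrt T\,W_G$ as in setting (G) whose law is within $\cO(N^{-D})$ of that of $W$ in total variation.
\end{lemma}

\begin{proof}
We follow~\cite{EPRSY}. Let $f$ be the density of one rescaled entry and $\Sigma$ its covariance matrix. Let $\Sigma_G$ be the covariance matrix of the corresponding entry of $\sqrt NW_G$, and let $\mathcal L$ generate the Brownian motion with covariance $\Sigma_G$. For $k_0\geq2$, set
\begin{displaymath}
f_T:=\sum_{k<k_0}\frac{(-T\mathcal L)^kf}{k!}.
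\end{displaymath}
Each $\mathcal L^kf$ is $f$ times a polynomially bounded function. Differentiating $e^{T\mathcal L}f_T$ in $T$ thus gives $\|e^{T\mathcal L}f_T-f\|_{L^1}\lesssim T^{k_0}$. Moreover, $f_T$ has total mass one, mean zero and covariance $\Sigma-T\Sigma_G$.

For small $c>0$ and large $N$, we have $f/2\leq f_T\leq2f$ on the set $|w|\leq T^{-c}$. Restrict $f_T$ to this set and normalize it. Since $f$ has all moments, this changes $f_T$ in $L^1$, as well as its first two moments, by $\cO(T^{k_0})$. An affine map within $\cO(T^{k_0})$ of the identity restores the mean and the covariance. After convolution with the Gaussian, this map changes the law by $\cO(T^{k_0-1/2})$ in total variation. We take the resulting law for the entry of $\sqrt NW'$; its moments are uniformly bounded. It remains to choose $k_0$ such that $N^2T^{k_0-1}\leq N^{-D}$.
\end{proof}

\end{document}
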